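# Randomized Greedy Edge Coloring with Arbitrary Arrival Orders: A Threshold at Degree $\sqrt n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the randomized greedy algorithm for online edge coloring, which gives each arriving edge a uniformly random available color. Bar-Noy, Motwani and Naor conjectured that, on $n$-vertex graphs of large maximum degree $\Delta$, it succeeds with $(1+o(1))\Delta$ colors for every arrival order. This is what one predicts from a *mean-field approximation* in which the free colors at different vertices are independent. For general graphs and orders, the prediction had been confirmed only in the dense case.

We determine the polynomial range of degrees in which the conjecture holds. Our main result is that it holds for every simple graph and every fixed order once $\Delta\ge\sqrt n\,(\log n)^{O(1)}$. We then show that the exponent $1/2$ is optimal. The main proof controls the fluctuations of neighborhood averages in mean square, and uses Kempe chains to show that the colors interact only at second order in these fluctuations.

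## 1. Introduction

We consider the simplest randomized rule for coloring edges online. A palette of $k$ colors is fixed, and the edges of a graph arrive in an order chosen in advance. Each edge receives a uniformly random color among those not yet used at either endpoint. The rule, called *randomized greedy*, fails if there is no such color. For a graph with $n$ vertices and maximum degree $\Delta$, at least $\Delta$ colors are needed and $2\Delta-1$ always suffice. Bar-Noy, Motwani and Naor [1] conjectured in 1992 that $(1+o(1))\Delta$ colors suffice with high probability whenever $\Delta=\omega(\log n)$. (We use the formulation in [3, 5].)

Behind the conjecture is a mean-field picture: the sets of free colors at different vertices should resemble independent random sets. On trees this is exact for the two ends of an arriving edge. Dudeja, Goswami and Saks [5] proved the conjecture for uniformly random orders, and for arbitrary orders when $n=O(\Delta)$. They left open how far the density assumption can be weakened. At the other extreme, even $2\Delta-2$ colors can fail when $\Delta\le\frac14\log_2n$ [3]. This leaves two questions: (1) Is the mean-field picture correct for arbitrary orders when $\Delta$ is polynomially smaller than $n$? (2) If so, down to which degree?

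### 1.1. Contributions

We answer both questions, showing that the threshold is $\Delta=n^{1/2+o(1)}$.

Our starting point is an idea of Sridhar and Kar [11]. To justify a mean-field approximation on an arbitrary network, they follow neighborhood averages instead of individual states. They control the fluctuations of these averages in mean square over the network, where the Frobenius norm of the interaction matrix sets the scale, and they close the estimate on a deterministic family of test functionals. We apply this scheme to each color class. Their final step, Grönwall's inequality on a bounded time interval, is unavailable here, because an arbitrary order can pass errors through an unbounded number of successive layers.

*Success above the threshold.* We prove the conjecture for $\Delta\ge\sqrt n\,(\log n)^{O(1)}$. We condition on the history of one color and exchange two *other* colors along Kempe chains. This shows that the rate at which the first color is used differs from its mean-field value by an amount that is *quadratic* in the neighborhood fluctuations. The mean-square estimate therefore closes on itself, with no Grönwall factor. See Theorem 4.2.

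*Optimality of the exponent.* We match this with inputs on only $\Delta^{2+\eta}$ vertices that amplify the algorithm's own noise until the coloring cannot be completed. See Theorem 4.4.

### 1.2. Further related work

Other online algorithms are known to use $(1+o(1))\Delta$ colors [2, 3]. Our results concern randomized greedy itself. Experiments in [3] suggest that an *adaptive* adversary can build up color biases against it.

Several of our ingredients come from earlier work. Intersections of free sets are studied through martingales in [5]. The one-color process of Section 3 is the matching rule used in [9]; see also [4]. The alternating-path argument for its sensitivity is standard in online matching [7]. Conditioning a particle's drift on its own history is familiar from propagation of chaos [10]. Our amplification criterion is of Kesten–Stigum type [8]. Appendix A replaces neighborhood averages by population averages through a spectral bound, as in [11].

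### 1.3. Organization

Section 2 fixes notation, Section 3 describes the process, and Section 4 states the results. Sections 5 and 6 prove the main theorem. Section 7 proves optimality, with one computation deferred to Appendix A.

## 2. Notation

A vector $f\in\mathbb R^k$ has one coordinate $f^c$ for each color $c$. Products and absolute values of vectors are coordinatewise. We write $\langle f\rangle=k^{-1}\sum_cf^c$ and $\|f\|=\langle f^2\rangle^{1/2}$, and $\mathbf e_c$ is a standard basis vector. Uniform averages are written $\operatorname{avg}$. The *drift* of a process at a step is its conditional mean increment.

We use four standard inequalities.

**Freedman's inequality** [12]. Let $M_t$ be a martingale of $d_1\times d_2$ matrices with $M_0=0$ and increments $D_t$ satisfying $\|D_t\|_{\rm op}\le R$. Suppose that the sums of the conditional expectations of $D_tD_t^\top$ and of $D_t^\top D_t$ both have operator norm at most $v$. Then
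$$\mathbb P\Big(\max_t\|M_t\|_{\rm op}\ge x\Big)\le(d_1+d_2)\exp\Big(-\frac{x^2}{2v+2Rx/3}\Big).$$

**The dual Doob inequality** [6]. For any filtration $(\mathcal G_t)$, any nonnegative random variables $\rho_t$ (not necessarily adapted), and $q\ge1$,
$$\Big\|\sum_t\mathbb E[\rho_t\mid\mathcal G_{t-1}]\Big\|_{L^q}\le q\Big\|\sum_t\rho_t\Big\|_{L^q}.\tag{2.1}$$

**The Marcinkiewicz–Zygmund inequality.** For independent centered $X_i$ and $q\ge2$,
$$\Big\|\sum_iX_i\Big\|_{L^q}\le2\sqrt q\Big(\sum_i\|X_i\|_{L^q}^2\Big)^{1/2}.\tag{2.2}$$

**Summation by parts.**
$$\Big|\sum_sa_sb_s\Big|\le\Big(\max_s|a_s|+\sum_s|a_{s+1}-a_s|\Big)\max_t\Big|\sum_{s\le t}b_s\Big|.\tag{2.3}$$

## 3. The coloring process and its mean-field approximation

An *input* is a simple graph on $n$ vertices with a fixed order $e_1,\dots,e_m$ of its edges. We assume that all degrees are at most $(1-\varepsilon)k$. A color is *free* at a vertex if no edge there has received it. It is *available* for an edge if it is free at both ends.

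Suppose the first $t$ edges have been colored. Let $X_u^c(t)$ indicate that $c$ is free at $u$. The fraction of free colors, $p_u(t)=\langle X_u(t)\rangle\ge\varepsilon$, is determined by the input. Define
$$y_u=X_u/p_u,\qquad\xi_u=y_u-1,\qquad T_S=\Big\langle\prod_{u\in S}y_u\Big\rangle-1 .$$
We call $T_S$ the *overlap* of the vertex set $S$. Note that $\langle\xi_u\rangle=0$ and $T_{uv}=\langle\xi_u\xi_v\rangle=\langle y_u\xi_v\rangle$. In a formula concerning step $t$, variables without a time argument are evaluated at time $t-1$.

The number of colors available for $e_t=uw$ is
$$Z_t=\frac{1+\zeta_t}{r_t},\qquad\text{where }\ \zeta_t=T_{uw}(t-1),\quad r_t=\frac1{kp_up_w}.\tag{3.1}$$
If $e_t$ receives color $c$, then
$$y_u(t)-y_u(t-1)=\frac1{p_u(t)}\Big(\frac{y_u}k-\mathbf e_c\Big).\tag{3.2}$$
This has probability $y_u^cy_w^c/(k(1+\zeta_t))$, so the drift of $y_u$ is
$$-\frac{y_u}{kp_u(t)}\Big(\xi_w-\frac{\zeta_t}{1+\zeta_t}\,y_w\Big).\tag{3.3}$$

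The mean-field approximation sets $\zeta_t=0$. A single color class then follows the **one-color process**: each edge $e_t$ tosses an independent coin with success probability $r_t$, and joins a matching if the coin succeeds and both of its ends are uncovered.

The neighborhood averages that we follow are the *local fields*
$$h_u(t)=\frac1k\sum_{s\le t:\ e_s=uw}\xi_w(s-1),\qquad H_u^c(t)=\max_{s\le t}|h_u^c(s)|.\tag{3.4}$$
Each sequence $t\mapsto y_u^c(t)$ increases until it possibly drops to zero. Hence any product of boundedly many of the sequences $y_u^c$, $\xi_u^c$ and $1/p_u$ has supremum and total variation $\varepsilon^{-O(1)}$ when $\varepsilon\le1/2$. By (2.3), inserting such a product as a weight in (3.4) gives a sum of size at most $\varepsilon^{-O(1)}H_u^c(t)$.

## 4. Results

### 4.1. Preliminaries

The benchmark for arbitrary orders is the following theorem.

**Theorem 4.1** (Dudeja, Goswami and Saks [5]). *Fix $\varepsilon\in(0,1)$ and $M>1$. If $n$ is large and $\Delta>n/M$, then randomized greedy with $\lceil(1+\varepsilon)\Delta\rceil$ colors succeeds with probability $1-2^{-\Omega(\Delta)}$.*

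A slight strengthening also appears in [5]. Their theorem allows the edges to be chosen adaptively. We treat fixed inputs, which is the setting of the conjecture.

### 4.2. Success above the threshold

**Theorem 4.2.** *There are absolute constants $K_0,n_0$ such that the following holds. Let $n\ge n_0$, $0<\varepsilon\le1/2$ and*
$$k\ge\sqrt n\,\big(\varepsilon^{-1/\varepsilon}\log n\big)^{K_0}.$$
*On every input with $n$ vertices and maximum degree at most $(1-\varepsilon)k$, randomized greedy with $k$ colors succeeds with probability at least $1-1/n$.*

Taking $\varepsilon=(\log\log n)^{-1/2}$ proves the conjecture for all $\Delta\ge\sqrt n(\log n)^{2K_0}$.

*Remark 4.3 (The Frobenius norm).* Let $W$ be the adjacency matrix divided by $k$. Over a bounded time horizon, the error parameter of [11] is $\|W\|_F/\sqrt n$. Our error parameter is $\sqrt n/k$, which is the natural upper bound on $\|W\|_F/\sqrt k$. The normalization changes because an arbitrary order can concentrate the noise of the whole graph on about $k$ vertices.

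### 4.3. Optimality of the exponent

**Theorem 4.4.** *For every $\eta>0$ there is $\varepsilon>0$ such that, for all large $k$, some input with at most $k^{2+\eta}$ vertices and maximum degree at most $(1-\varepsilon)k$ makes randomized greedy with $k$ colors fail with probability at least $1-1/k$.*

Padding this input with a star and isolated vertices gives the following dichotomy.

**Corollary 4.5.** *Fix $\alpha\in(0,1)$ and let $\Delta=\lfloor n^\alpha\rfloor$. If $\alpha>1/2$, randomized greedy succeeds with high probability with $(1+o(1))\Delta$ colors on every $n$-vertex input of maximum degree $\Delta$. If $\alpha<1/2$, there is $\varepsilon>0$ such that, for each $k\le(1+\varepsilon)\Delta$, it fails with high probability on some such input.*

## 5. Accuracy of the mean-field approximation: Proof of Theorem 4.2

The algorithm cannot fail if $k>2n$, so assume $k\le2n$. Set
$$\Lambda=\varepsilon^{-1/\varepsilon}\log n,\qquad\theta=\sqrt n/k,\qquad\gamma=\theta^{2/3},\qquad B=\log^3n .$$
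Then $\theta\le\Lambda^{-K_0}$ and $1/k\le2\theta^2$.

In Sections 5 and 6, both $f\lesssim g$ and $f=\tilde O(g)$ mean $|f|\le\Lambda^Cg$ for an absolute constant $C$ that does not depend on $K_0$. We choose $K_0$ last, so that any quantity that is $\tilde O(\theta^{1/3})$ is as small as we wish. Note that $r_t\lesssim1/k$ and $\sum_tr_t\lesssim n$.

### 5.1. A randomized stopping time

Define
$$E^c(t)^2=\frac1k\sum_uH_u^c(t)^2,\qquad V(t)^2=\frac1{k^2}\sum_{s\le t}\zeta_s^2,\qquad z_u(t)=\frac1k\sum_{s\le t:\ u\in e_s}|\zeta_s| .$$
By Cauchy–Schwarz,
$$\sum_uz_u(t)^2\le2kV(t)^2.\tag{5.1}$$
Let $Y(t)$ be the largest of the numbers $H_u^c(t)$, $E^c(t)$, $V(t)$ and $|T_S(s)|$, over all $u$, $c$, $s\le t$ and $|S|\in\{2,3\}$. It is nondecreasing, and $Y(0)=0$.

Let $U$ be an independent exponential variable of mean one, and put
$$\Gamma=\gamma\big(1+\min\{U,B\}\big).$$
Let $\tau$ be the first $t$ with $Y(t)\ge\Gamma$, or $m$ if there is none. The threshold is random so that conditioning on not having stopped reweights colorings smoothly.

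If $t\le\tau$, then $Y(t-1)\lesssim\gamma$. In particular $|\zeta_t|\le1/2$, so $e_t$ is colored and $1/Z_t\le2r_t$. It therefore suffices to prove that $Y(\tau)<\gamma$ with probability at least $1-1/n$.

### 5.2. Comparison with the one-color process

Encode a matching by the vector $\sigma$ of times at which the vertices are covered, with $\sigma_w=\infty$ if $w$ is never covered. A function of $\sigma$ with values in a Euclidean space is *$L$-Lipschitz* if changing one coordinate moves it by at most $L$.

Define $h_u(t;\sigma)$ by (3.4), with $\xi_w(s-1)$ replaced by $\mathbf 1(\sigma_w\ge s)/p_w(s-1)-1$. Let $\mu_u(t)$ be its mean in the one-color process. Our deterministic test functionals are
$$f_u(\sigma)=\max_t|h_u(t;\sigma)-\mu_u(t)|,\qquad f_*(\sigma)=\Big(\frac1k\sum_uf_u(\sigma)^2\Big)^{1/2}.$$
Changing $\sigma_w$ affects only the at most $k$ neighbors of $w$, and one summand for each. Thus all these functionals are $1/(\varepsilon k)$-Lipschitz.

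**Lemma 5.1.** *The one-color process has the following properties.*

1. *Let $F$ be $L$-Lipschitz, and fix a history of $t-1$ steps that leaves both ends of $e_t$ uncovered. The conditional means of $F$ given that $e_t$ is accepted and given that it is rejected differ by $\tilde O(L)$.*
2. *$\mathbb Ef_u\lesssim\theta$ for every $u$, and $\mathbb Ef_*\lesssim\theta$.*

Now fix a color $c$ in the true process. Let $I_t$ indicate that $t\le\tau$ and $c$ is available for $e_t$. Let $J_t$ indicate that $t\le\tau$ and $e_t$ receives $c$. Let $\mathcal G_t$ be generated by $J_1,\dots,J_t$ and the events $\{\tau\ge s\}$ for $s\le t+1$. Then $I_t$ is $\mathcal G_{t-1}$-measurable. Put $\hat r_t=\mathbb E[J_t\mid\mathcal G_{t-1}]$, so that $\hat r_t\le2r_t$.

The next lemma is the main step. The important feature is that $\gamma$ appears squared.

**Lemma 5.2.** *For each color $c$, with probability at least $1-n^{-10}$,*
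$$\sum_t|\hat r_t-r_tI_t|\lesssim k\gamma^2 .$$

Both lemmas are proved in Section 6. Together they control the local fields.

**Lemma 5.3.** *With probability at least $1-n^{-2}$, we have $H_u^c(\tau)\lesssim\theta$ and $E^c(\tau)\lesssim\theta$ for all $u$ and $c$.*

*Proof.* Fix $c$, and let $f$ be $f_*$ or one of the $f_u$. For $t\le\tau$, let $\Phi_t$ be the conditional mean of $f$ in the one-color process, given that its first $t$ decisions are $J_1,\dots,J_t$. Then
$$\Phi_t-\Phi_{t-1}=(J_t-r_tI_t)\nabla_t,$$
where $\nabla_t$ is $\mathcal G_{t-1}$-measurable and $|\nabla_t|\lesssim1/k$ by Lemma 5.1. (Set $\nabla_t=0$ when $I_t=0$.) Therefore
$$\Phi_\tau=\Phi_0+\sum_t(J_t-\hat r_t)\nabla_t+\sum_t(\hat r_t-r_tI_t)\nabla_t .$$
The first term is $\tilde O(\theta)$ by Lemma 5.1. The second is a martingale with increments $\tilde O(1/k)$ and total conditional variance $\tilde O(n/k^2)$. By Freedman's inequality it is $\tilde O(\theta)$ with probability at least $1-n^{-10}$. The third is $\tilde O(\gamma^2)=\tilde O(\theta^{4/3})$ on the event of Lemma 5.2. A union bound gives $\Phi_\tau\lesssim\theta$ for all $c$ and $f$, with the stated probability.

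Put $F_u^c=\max_{t\le\tau}|h_u^c(t)-\mu_u(t)|$. Every continuation of $J_1,\dots,J_\tau$ has $f_u\ge F_u^c$. Hence
$$F_u^c\lesssim\theta,\qquad\Big(\frac1k\sum_u(F_u^c)^2\Big)^{1/2}\lesssim\theta .$$
Since $\langle h_u(t)\rangle=0$, we have $|\mu_u(t)|\le\langle F_u\rangle$ for $t\le\tau$. So $H_u^c(\tau)\le F_u^c+\langle F_u\rangle$, and the triangle inequality finishes the proof. ∎

### 5.3. From local fields to overlaps

*Proof of Theorem 4.2.* Let $|S|\in\{2,3\}$. The overlap $T_S$ changes at no more than $3k$ steps, each time by $\tilde O(1/k)$, by (3.2). By Freedman's inequality, with probability at least $1-n^{-2}$ the martingale parts of all the stopped overlaps remain $\tilde O(k^{-1/2})$. We work on this event and that of Lemma 5.3, and evaluate $H$, $z$ and $V$ at $\tau$.

The at most three edges inside $S$ contribute $\tilde O(1/k)$ to $T_S$. Let $S=\{u,v\}$ and $e_s=uw$ with $w\ne v$. By (3.3), the drift of $T_{uv}=\langle y_u\xi_v\rangle$ at step $s$ is
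$$-\frac{\langle y_u\xi_v\xi_w\rangle}{kp_u(s)}+\frac{\zeta_s}{1+\zeta_s}\cdot\frac{T_{uvw}-T_{uw}}{kp_u(s)} .$$
Sum over $s$. We bound the first term by summation by parts in each color, and the second using $Y(s-1)\lesssim\gamma$. For $t\le\tau$ this gives
$$|T_{uv}(t)|\lesssim k^{-1/2}+\langle H_u\rangle+\langle H_v\rangle+\gamma(z_u+z_v).\tag{5.2}$$
For $|S|=3$, the same argument, with the coefficient of $\zeta_s$ bounded simply by $\tilde O(1/k)$, gives
$$|T_S(t)|\lesssim k^{-1/2}+\sum_{u\in S}\big(\langle H_u\rangle+z_u\big).\tag{5.3}$$

Since $z_u\lesssim\gamma$, (5.2) shows that all pair overlaps are $\tilde O(\theta)$. This improves the bound on $z_u$ to $\tilde O(\theta)$, and then (5.3) shows that all triple overlaps are $\tilde O(\theta)$.

Finally, square (5.2) and sum over the edges. Using (5.1),
$$V^2\lesssim\frac n{k^2}+\frac1k\sum_u\langle H_u^2\rangle+\frac{\gamma^2}k\sum_uz_u^2\lesssim\theta^2+\gamma^2V^2 .$$
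The last term can be absorbed on the left, so $V\lesssim\theta$. Altogether $Y(\tau)\lesssim\theta=\theta^{1/3}\gamma$. For large $K_0$ this gives $Y(\tau)<\gamma$. ∎

## 6. Alternating paths: Proofs of Lemmas 5.1 and 5.2

### 6.1. Sensitivity of the one-color process

*Proof of Lemma 5.1.* Run two copies of the process after time $t$ with the same coins, starting from sets of uncovered vertices that differ in one vertex. At every later time the sets differ in exactly one vertex. The discrepancy moves from $x$ to $w$ only when an edge $xw$ is accepted in one of the copies.

For every vertex $x$,
$$\sum_{s:\ x\in e_s}r_s\le\frac1\varepsilon\sum_{s:\ x\in e_s}\frac1{kp_x(s-1)}\le\frac1\varepsilon\log\frac1\varepsilon .$$
Also $r_s\le1/2$. So whenever the discrepancy reaches $x$, all later coins at $x$ fail with conditional probability at least $\varepsilon^{2/\varepsilon}$. The discrepancy therefore visits at most $\varepsilon^{-2/\varepsilon}\le\Lambda^2$ vertices in expectation. All other vertices have the same covering time in both copies. Changing the status of the two ends of $e_t$ one at a time proves Item 1.

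By Item 1 and the orthogonality of Doob martingale increments, any $L$-Lipschitz $F$ satisfies
$$\mathbb E|F-\mathbb EF|^2\lesssim L^2\sum_tr_t\lesssim nL^2,\tag{6.1}$$
where $|\cdot|$ is the Euclidean norm.

List the summands of $h_u(m;\sigma)$ in order, and let $G_u$ be the vector of their sums over all dyadic blocks. Each summand lies in $O(\log k)$ blocks. So both $G_u$ and the concatenation $k^{-1/2}(G_u)_u$ are $\tilde O(1/k)$-Lipschitz. Each initial segment is a disjoint union of $O(\log k)$ blocks, so $f_u^2\lesssim|G_u-\mathbb EG_u|^2$. Item 2 follows from (6.1). ∎

### 6.2. Kempe chains are short

For distinct colors $a,b$, an *$ab$-chain* is a component of the spanning subgraph formed by the edges colored $a$ or $b$. It is a path or a cycle, and its size is its number of vertices. Put $\ell=\lceil2B/\varepsilon\rceil$, so that $\ell\lesssim1$.

**Lemma 6.1.** *With probability at least $1-e^{-B}$, every chain at time $\tau$ has size at most $\ell$.*

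*Proof.* Fix a path with $\ell$ edges and prescribe the colors $a,b$ alternately along it. Let $t$ be the latest arrival time of its edges. Let $\Omega$ be the set of proper colorings of $e_1,\dots,e_t$ that obey the prescription and have $Y(t-1)<(1+B)\gamma$.

If a path edge $e_{t'}$ is prescribed color $c$, say that $c$ is *reserved* at both of its ends at all steps before $t'$. For an edge $e_s$ outside the path, let $N_s$ count its available colors that are reserved at one of its ends, and put $Z_s'=Z_s-N_s$. For path edges put $Z_s'=1$. Given the earlier colors, at most $Z_s'$ choices at step $s$ can lead into $\Omega$. Hence $\sum_\Omega\prod_s(1/Z_s')\le1$, and
$$\mathbb P(\Omega)\le\max_\Omega\prod_{s\le t}\frac{Z_s'}{Z_s}.$$

Consider a coloring in $\Omega$. If $e_s=xw$ with $x$ on the path and $w$ off it, each color $c$ reserved at $x$ contributes
$$\frac{X_w^c}{Z_s}=\frac{1+\xi_w^c}{kp_x(1+\zeta_s)}$$
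to $N_s/Z_s$. Sum this over the steps before the time $t'$ at which the reservation ends. At most $\ell$ edges at $x$ are omitted, so by summation by parts the total is $-\log p_x(t'-1)+\tilde O(\gamma)$.

Now use $1-N_s/Z_s\le e^{-N_s/Z_s}$. Each path edge $e_{t'}=xx'$, together with its two reservations, contributes a factor of at most
$$\frac{p_x(t'-1)\,p_{x'}(t'-1)}{Z_{t'}}\,e^{\tilde O(\gamma)}=\frac{e^{\tilde O(\gamma)}}k .$$
Thus $\mathbb P(\Omega)\le2k^{-\ell}$. There are at most $k^2n((1-\varepsilon)k)^\ell$ choices of colors and path. The probability of a chain of size greater than $\ell$ is therefore at most $2k^2ne^{-\varepsilon\ell}\le e^{-B}$. ∎

### 6.3. The switching argument

*Proof of Lemma 5.2.* Fix $t$ and write $e_t=uv$. For colors $a\ne b$, put $D_x^{ab}=X_x^a-X_x^b$. Expanding the product gives $\sum_{a\ne b}D_u^{ab}D_v^{ab}=2k(Z_t-1/r_t)$, where the sum is over ordered pairs. Hence, on $\{\tau\ge t\}$,
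$$\hat r_t-r_tI_t=-\frac{r_tI_t}{2k}\sum_{a\ne b}\mathbb E\Big[\frac{D_u^{ab}D_v^{ab}}{Z_t}\Bigm|\mathcal G_{t-1}\Big].\tag{6.2}$$

Let $P$ and $Q$ be the $ab$-chains of $u$ and $v$ at time $t-1$. Put $g_x=H_x^a+H_x^b+z_x$, also at time $t-1$. Define
$$\rho_t^{ab}=\begin{cases}1&\text{if }P=Q,\ \text{or }\max\{|P|,|Q|\}>\ell,\ \text{or }Y(t-1)>B\gamma,\\[2pt] \sum_{x\in P\cup Q}g_x^2&\text{otherwise.}\end{cases}$$
We claim that if $c\notin\{a,b\}$, then on $\{\tau\ge t\}$,
$$\Big|\mathbb E\Big[\frac{D_u^{ab}D_v^{ab}}{Z_t}\Bigm|\mathcal G_{t-1}\Big]\Big|\lesssim\frac1k\,\mathbb E\Big[\rho_t^{ab}+\frac1{k\gamma}\Bigm|\mathcal G_{t-1}\Big].\tag{6.3}$$
We drop the superscript on $D$ while proving this.

*The conditional law.* Let $\omega$ be a proper coloring of $e_1,\dots,e_{t-1}$. The probability that the algorithm produces $\omega$ and $\tau\ge t$ is
$$\pi(\omega)=\chi\big(Y(t-1)\big)\prod_{s<t}\frac1{Z_s}.$$
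Here $\chi(y)=\mathbb P(\Gamma>y)$, which equals $\exp(-(y/\gamma-1)_+)$ for $y<(1+B)\gamma$ and vanishes otherwise. On $\{\tau\ge t\}$, conditioning on $\mathcal G_{t-1}$ restricts $\pi$ to the colorings with a given set of edges of color $c$. Exchanging $a$ and $b$ on a chain preserves this restriction.

The colorings with $D_uD_v\ne0$, $P\ne Q$ and $|P|,|Q|\le\ell$ split into orbits $\{\omega,\omega^P,\omega^Q,\omega^{PQ}\}$ under the exchanges on $P$ and on $Q$. For any other coloring, either $D_uD_v=0$ or $\rho_t^{ab}=1$, and the bound $1/Z_t\lesssim1/k$ suffices. The same holds for an orbit whose members all have $Y(t-1)>B\gamma$. So consider an orbit with a member $\omega$ for which $Y(t-1)\le B\gamma$.

*The effect of an exchange on $\chi$.* The exchanges alter two colors at no more than $2\ell$ vertices. Each $H_x^d$, each $E^d$ and each overlap therefore changes by $\tilde O(1/k)$. At most $2\ell k$ of the $\zeta_s$ change, so the same bound holds for $V$. Thus $Y(t-1)$ varies by $\tilde O(1/k)$ over the orbit. It stays below $(1+B)\gamma$, and $\log\chi$ varies by $\tilde O(1/(k\gamma))$.

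*The effect of an exchange on the $Z_s$.* Exchanging on $P$ negates $D_x(s)$ for all $x\in P$ and all $s<t$, and preserves $X_x^a+X_x^b$. For $e_s=xw$, the colors $a$ and $b$ contribute
$$\tfrac12(X_x^a+X_x^b)(X_w^a+X_w^b)+\tfrac12D_xD_w$$
to $Z_s$. So $Z_s$ changes by $-D_xD_w$ if exactly one end of $e_s$ lies in $P$, and is otherwise unchanged.

Let $\phi_P$ be the resulting change in $-\sum_{s<t}\log Z_s$. At most $\ell k$ edges meet $P$, and at most $\ell^2$ have both ends in $P$. Taylor expansion and (3.1) give
$$\phi_P=\sum_{x\in P}\ \sum_{s<t:\ e_s=xw}\frac{(y_x^a-y_x^b)(\xi_w^a-\xi_w^b)}{k(1+\zeta_s)}+\tilde O(1/k).$$
Removing the factors $1+\zeta_s$ costs $\tilde O(z_x)$ for each $x$. Summation by parts then yields
$$|\phi_P|\lesssim\sum_{x\in P}g_x+\frac1k\lesssim\gamma .$$
The same holds for $Q$. Since the graph is simple, at most $\ell^2$ edges join $P$ to $Q$. The change under the double exchange is therefore $\phi_P+\phi_Q+\tilde O(1/k)$. Also, $\log Z_t$ varies by $\tilde O(1/k)$ over the orbit.

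*Cancellation.* Each single exchange negates $D_uD_v$. The sum of $\pi D_uD_v/Z_t$ over the orbit thus has absolute value
$$\frac{\pi(\omega)}{Z_t(\omega)}\Big|(1-e^{\phi_P})(1-e^{\phi_Q})+\tilde O\Big(\frac1{k\gamma}\Big)\Big|\lesssim\frac{\pi(\omega)}k\Big(\rho_t^{ab}(\omega)+\frac1{k\gamma}\Big).$$
Summing over orbits proves (6.3).

*Summing over time.* Fewer than $2k$ pairs in (6.2) involve $c$, and for each of them the conditional expectation is $\tilde O(1/k)$. Consequently
$$|\hat r_t-r_tI_t|\lesssim\frac1k\mathbb E[\rho_t\mid\mathcal G_{t-1}],\qquad\rho_t:=\mathbf 1(\tau\ge t)\Big(\frac1{k\gamma}+\frac1{k^2}\sum_{a\ne b}\rho_t^{ab}\Big).\tag{6.4}$$

Let $\mathcal B$ be the event that $\Gamma>B\gamma$ or that some chain at time $\tau$ has size greater than $\ell$. By Lemma 6.1, $\mathbb P(\mathcal B)\le4e^{-B}$.

Suppose that $\mathcal B$ does not occur, and fix $a,b$. Chains only grow with time. So at most $n\ell$ steps have $P=Q$, and each vertex belongs to $P\cup Q$ at no more than $\ell k$ steps. By (5.1), $\sum_xg_x^2\lesssim k\gamma^2$ at time $\tau-1$, and each $g_x$ is nondecreasing. Hence
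$$\sum_t\rho_t\lesssim\frac{nk}{k\gamma}+n+k^2\gamma^2\lesssim k^2\gamma^2,$$
where we used $n=k^2\gamma^3$.

On $\mathcal B$ we still have $\sum_t\rho_t\lesssim nk$. With $q=10\log n$, we have $\mathbb P(\mathcal B)^{1/q}\le1/k$ for large $n$. Thus $\|\sum_t\rho_t\|_{L^q}\lesssim k^2\gamma^2$. The lemma follows from (6.4), (2.1) and Markov's inequality for the $q$th moment. ∎

## 7. Amplification of noise: Proof of Theorem 4.4

Notation introduced in Sections 5 and 6 is no longer in force. Let $\beta=\min\{\eta,1\}/10$, and let $b$ be a large integer depending on $\beta$. All constants below may depend on $\beta$ and $b$, but not on $k$. Put
$$N=\lceil k^{1+4\beta}\rceil,\qquad d=\lfloor k/(2b)\rfloor,\qquad\vartheta=k^{-1/2+\beta},\qquad\psi=k^{-1/2-3\beta}.$$
Then $\vartheta^2\le\psi$, $k\vartheta/N\le\psi$ and $\psi\sqrt N\le2k^{-\beta}$.

We build a random input. A *class* is a set of $N$ vertices. To *join* two classes is to present edges between them, each chosen uniformly from the pairs not yet used.

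**Definition 7.1** (Gadgets). A gadget of level $0$ is a class of isolated vertices, which is also its *output*. A gadget of level $i\ge1$ begins with $2b$ disjoint independent gadgets of level $i-1$, with outputs $A_1,B_1,\dots,A_b,B_b$. Its *last stage* has two parts.

1. For each $j$, join $A_j$ to $B_j$ until both have average degree $k-2d$.
2. Join a new class $R$ to $A_1,\dots,A_b$ in turn, using $dN$ edges each time.

The output is $R$. Its average degree is $bd\le k/2$.

For a class $A$, let $\Xi_A$ be the $N\times k$ matrix with rows $\xi_u$, and define
$$\delta_A=\operatorname{avg}_{u\in A}\xi_u,\qquad\kappa_A=\|\Xi_A\|_{\rm op}/\sqrt{Nk}.$$
The vector $\delta_A$ is the color bias of the class. The next lemma, proved in Appendix A, says that each level multiplies the variance of a small bias by a large constant $\lambda^2$.

**Lemma 7.2.** *Each gadget can be declared good or bad, by a rule that depends only on its own edges and colors and is invariant under permuting the colors, so that the following holds. Level-$0$ gadgets are good. In a good gadget all edges are colored, and the output degrees are within $O(k\vartheta)$ of their average.*

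*Give a good gadget the values $(\delta,\kappa)$ of its output, and a bad gadget the values $(0,1)$. For a gadget of level $i\ge1$, let $(\delta_j,\kappa_j)_{j\le2b}$ be the values of its subgadgets. Put $D^c=\max_j|\delta_j^c|$ and $\bar\kappa=\max_j\kappa_j$. Then*
$$\delta=\sum_{j\le2b}g_j\delta_j+\nu+\varrho,\tag{7.1}$$
*where:*

1. *The $g_j$ are deterministic and do not depend on $i$, and $\lambda^2:=\sum_jg_j^2$ lies in $[b/64,2b]$.*
2. *Given the subgadgets, $\nu$ has mean zero. For $q\ge2$, $\|\nu^c\|_{L^q}\le CqN^{-1/2}$. At level $1$, $\|\nu^c\|_{L^2}\ge c_0N^{-1/2}$.*
3. *For an event $\mathcal N$ of probability at most $e^{-k^\beta}$,*
$$|\varrho^c|\le C\big((D^c)^2+\bar\kappa^2+\psi+\mathbf 1_{\mathcal N}\big),\qquad\kappa\le C\big(\|D\|+\bar\kappa^2+k^{-2\beta}\bar\kappa+\vartheta+\mathbf 1_{\mathcal N}\big).$$

*Proof of Theorem 4.4.* Let $s_i=\lambda^iN^{-1/2}$. Let $L$ be the largest integer with $s_L\le s_*$, where $s_*<1$ is a small constant chosen below. Since $\lambda^L\le k$, we can choose $b$ so that $\lambda\ge32$ and $2^{7L}\le k^\beta$.

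Put $q_i=2^{L-i+1}$ and $a_i=q_i^2s_i$. Then, for large $k$,
$$a_{i-1}\le a_i\le4s_*,\qquad\sum_{i\le L}a_i^2/s_i\le32s_*,\qquad\|\mathbf 1_{\mathcal N}\|_{L^{q_i}}\le\psi .$$

*Upper bounds.* Fix a color. Write $\delta_{(i)},\nu_{(i)},\varrho_{(i)}$ for its coordinates at level $i$, and $\kappa_{(i)}$ for the value of $\kappa$. Since $\langle\delta\rangle=0$, color symmetry shows that $\delta_{(i)}$ is centered. Hence $\varrho_{(i)}$ is centered too.

Iterate (7.1). For each $1\le j\le i$, the variable $\delta_{(i)}$ receives one linear combination of independent copies of $\nu_{(j)}$, and one of independent copies of $\varrho_{(j)}$. In each combination the squared coefficients sum to $\lambda^{2(i-j)}$. By (2.2),
$$\|\delta_{(i)}\|_{L^{q_i}}\le2\sqrt{q_i}\,s_i\,(Cq_i+\Sigma_i),\qquad\Sigma_i:=\sum_{j=1}^i\frac{\|\varrho_{(j)}\|_{L^{q_j}}}{s_j}.\tag{7.2}$$

We show by induction that
$$\|\delta_{(i)}\|_{L^{q_i}}\le Ka_i,\qquad\|\kappa_{(i)}\|_{L^{q_i}}\le K'(a_i+\vartheta),\tag{7.3}$$
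with $K=2C+2$ and a suitable constant $K'$. Both quantities vanish at level $0$.

Suppose (7.3) holds below level $i$. Since $q_{j-1}=2q_j$, Item 3 gives $\|\varrho_{(j)}\|_{L^{q_j}}\le C'(a_j^2+\psi)$ for $j\le i$, where $C'$ depends on $K$ and $K'$. Thus
$$\Sigma_i\le C'(32s_*+2k^{-\beta}).\tag{7.4}$$
By Jensen's inequality and color symmetry, the $L^q$ norm of $\|D\|$ is at most that of $D^c$ for $q\ge2$. So Item 3 also gives
$$\|\kappa_{(i)}\|_{L^{q_i}}\le C_1(a_i+\vartheta)\big(K+1+K'^2(a_i+\vartheta)+K'k^{-2\beta}\big),$$
with $C_1$ independent of $K$ and $K'$. Choose $K'=C_1(K+2)$, then $s_*$ small, then $k$ large. This gives the second bound in (7.3). It also gives $\Sigma_i\le1$, so the first bound follows from (7.2).

*A bias of constant size.* The noise terms of distinct gadgets are orthogonal, by independence and Item 2. Keeping only the variance contributed by level $1$, we obtain
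$$\|\delta_{(L)}\|_{L^2}\ge s_L\,(c_0/\lambda-\Sigma_L).$$
By (7.4) we may take $s_*$ so small that $\Sigma_L\le c_0/(2\lambda)$. Also $s_L\ge s_*/\lambda$, and $\delta$ is bounded. It follows that $\mathbb E\langle|\delta|\rangle$ is at least a positive constant at level $L$. So is the probability that such a gadget is good.

*Forcing failure.* Take two independent gadgets of level $L$, with outputs $A$ and $B$. Given that the second is good, $\delta_B$ has mean zero. By Jensen's inequality and boundedness, there is a constant $c_1>0$ such that, with probability at least $c_1$, both are good and $\langle|\delta_A-\delta_B|\rangle\ge c_1$.

Put $x_A=\operatorname{avg}_{u\in A}X_u$, and define $x_B$ likewise. On this event $x_A=(1-bd/k)(1+\delta_A)+O(\vartheta)$, and similarly for $B$. Hence
$$\langle|x_A-x_B|\rangle\ge c_1/3.\tag{7.5}$$
Let $\varepsilon=\min\{c_1/20,1/(8b)\}$. Add a fixed regular bipartite graph between $A$ and $B$ that raises their average degree to $\lfloor(1-2\varepsilon)k\rfloor$.

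Coloring an edge between $A$ and $B$ removes the same color from both classes, so it leaves $x_A-x_B$ unchanged. If all the new edges were colored, we would end with $\langle x_A\rangle=\langle x_B\rangle\le3\varepsilon$. Then $\langle|x_A-x_B|\rangle\le6\varepsilon$, contradicting (7.5). So the algorithm fails with probability at least $c_1$.

*Size and degrees.* Since $2b\le128\lambda^2$ and $\lambda^{2L}\le N$, the number of vertices is at most
$$4N(2b)^L\le4N^2\,2^{7L}=O(k^{2+9\beta}).$$
Every class has average degree at most $(1-2\varepsilon)k$. By the hypergeometric tail bound, all degrees are at most $(1-\varepsilon)k$ with probability $1-o(1)$. Hence some fixed input obeying this degree bound has failure probability at least $c_1/2$. Taking $\lceil\log^2k\rceil$ disjoint copies proves the theorem. ∎

## 8. Conclusion

For fixed arrival orders, the mean-field prediction for randomized greedy edge coloring holds down to degree $\sqrt n\,(\log n)^{O(1)}$, and the exponent $1/2$ cannot be lowered. The proof combines mean-square control of local fields with a cancellation over Kempe exchanges. We have not determined the behavior inside the window $\Delta=n^{1/2+o(1)}$, the best dependence on $\varepsilon$, or the threshold against adaptive adversaries, to which the switching argument does not apply.

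## Appendix A. Proof of Lemma 7.2

Let $c_*\in(0,1)$ be a small constant, fixed below. If $\bar\kappa>c_*$, declare the gadget bad and put $\nu=0$. Item 3 then holds because the $\delta_j$ are bounded and $\bar\kappa^2\ge c_*^2$.

Assume from now on that $\bar\kappa\le c_*$, so all subgadgets are good. The last stage has at most $bkN$ steps. At each step we reveal the edge and its color. We stop as soon as one of the following conditions fails.

- **(i)** For each join of the stage, let $U$ be the $N\times N$ matrix of its edges so far, and let $j$ be their number. Then $\|U-jN^{-2}\mathbf 1\mathbf 1^\top\|_{\rm op}\le k\vartheta$, and all row and column sums of $U$ are within $k\vartheta$ of $j/N$.
- **(ii)** $|T_{uw}|\le1/2$ whenever $u$ and $w$ lie in different classes of the stage.

Let $p_A=\operatorname{avg}_{u\in A}p_u$. This is deterministic and at least $d/k$. Until we stop, $p_u=p_A+O(\vartheta)$ for $u\in A$. So $y_u^c$, $1/p_u$ and $\kappa_A$ are bounded, and each color is chosen with probability $O(1/k)$ at each step. Write $p_u^+=p_u-1/k$ and $p_A^+=p_A-1/(kN)$, and let $\operatorname{dr}$ denote drift.

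*Drifts.* By the definition of $\kappa_B$, for scalars $a_w$ and $f\in\mathbb R^k$,
$$\|\operatorname{avg}_{w\in B}a_w\xi_w\|^2\le\kappa_B^2\operatorname{avg}_wa_w^2,\qquad\operatorname{avg}_{w\in B}\langle f\xi_w\rangle^2\le\kappa_B^2\|f\|^2.\tag{A.1}$$
In particular, $\|\delta_B\|\le\kappa_B$ and $\operatorname{avg}_wT_{uw}^2\le C\kappa_B^2$.

Consider a step of a join of $A$ and $B$. At least $N^2/2$ pairs are unused. Given that the edge is $uw$, (3.3) shows that the mean increment of $\xi_u$ is
$$-\frac{y_u}{kp_u^+}\big(\xi_w-T_{uw}y_w+O(T_{uw}^2)\big).\tag{A.2}$$
Fix $u$, let $a_w$ indicate that $uw$ is unused, and put $\bar\xi=\operatorname{avg}_wa_w\xi_w$. At most $k$ pairs at $u$ are used, so (A.1) gives $\|\bar\xi\|\le\|\delta_B\|+k^{-2\beta}\kappa_B$. Moreover $\operatorname{avg}_wa_wT_{uw}=\langle\xi_u\bar\xi\rangle$, and $\|\operatorname{avg}_wa_wT_{uw}\xi_w\|\le C\kappa_B^2$. Therefore
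$$\|\operatorname{dr}\xi_u\|\le\frac C{kN}\big(\|\delta_B\|+k^{-2\beta}\kappa_B+\kappa_B^2\big)=O\Big(\frac{\kappa_B}{kN}\Big).\tag{A.3}$$

Next, consider an inner product of a bounded vector depending on $u$ with a bounded vector depending on $w$. By (i), its average over unused pairs differs from its average over all pairs by $O(k\vartheta/N)=O(\psi)$. We apply this to
$$\frac{y_u^c}{p_u^+}\,\xi_w^c\qquad\text{and}\qquad\frac{y_u^c}{p_u^+}\,y_w^c\,\langle\xi_u\xi_w\rangle .$$
Over all pairs, the first averages to $(1/p_A^++O(|\delta_A^c|+\vartheta))\,\delta_B^c$. The second averages to $O(\kappa_A\kappa_B)$, by (A.1). So (A.2) gives
$$\operatorname{dr}\delta_A^c=-\frac1{kN}\Big(\frac{\delta_B^c}{p_A^+}+O\big((\delta_A^c)^2+(\delta_B^c)^2+\kappa_A^2+\kappa_B^2+\psi\big)\Big).\tag{A.4}$$

*Fluctuations.* Let $\mathcal N$ be the event that $\bar\kappa\le c_*$ and one of the following occurs.

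1. Condition (i) fails at some time.
2. At the start of the stage, $|T_{uw}|>1/4$ for some $u,w$ in different classes.
3. The martingale part of one of the stopped processes $\Xi_A/\sqrt{Nk}$, $T_{uw}$ or $\delta_A^c$ exceeds $\vartheta$ in operator norm or absolute value.

Each has probability $\exp(-\Omega(k^{2\beta}))$, as we now check.

For the first, fix $j$ and let the entries of $U$ be independent with mean $j/N^2$. Freedman's inequality with $v=k$ and $R=1$ bounds both the operator norm and the row and column sums. Conditioning on exactly $j$ edges costs a factor of at most $N^2+1$. Then take a union bound over $j$.

For the second, condition on the edges of the subgadgets and on $\bar\kappa\le c_*$. By color symmetry, the free sets of $u$ and $w$ are independent uniform sets of given sizes. The hypergeometric tail bound applies.

For the third, use (3.2) and Freedman's inequality.

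- The increment of $\Xi_A$ is a matrix $M$ with one nonzero row, of bounded Euclidean norm. Each row is chosen with probability $O(1/N)$ and each color with probability $O(1/k)$. So $\mathbb E\,MM^\top\preceq(C/N)I$ and $\mathbb E\,M^\top M\preceq(C/k)I$. This gives $v=O(N)$ and $R=O(1)$.
- The overlap $T_{uw}$ changes with probability $O(1/N)$, and then by $O(1/k)$. This gives $v,R=O(1/k)$.
- The increments of $\delta_A^c$ are $O(1/N)$ and have second moment $O(1/(kN^2))$. This gives $v,R=O(1/N)$.

Thus $\mathbb P(\mathcal N)\le e^{-k^\beta}$. Declare the gadget good if $\bar\kappa\le c_*$ and $\mathcal N$ does not occur.

*Bounds in a good gadget.* The operator norm of the drift of $\Xi_A/\sqrt{Nk}$ is at most $\max_u\|\operatorname{dr}\xi_u\|$. By (A.3) and the discrete Grönwall inequality, every class satisfies $\kappa_A\le C(\bar\kappa+\vartheta)$ up to the stopping time.

The drift of $T_{uw}$ is $O(\|\operatorname{dr}\xi_u\|+\|\operatorname{dr}\xi_w\|+1/(kN^2))$. Hence $|T_{uw}|\le1/4+C(\bar\kappa+\vartheta)$ up to and including the stopping time. For small $c_*$ this is less than $1/2$. So we never stop, and all edges are colored.

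Grönwall's inequality applied to (A.4) gives $|\delta_A^c|\le C(D^c+\bar\kappa^2+\vartheta)$ throughout the stage. The error term in (A.4) is therefore
$$O\big((D^c)^2+\bar\kappa^2+\psi\big).\tag{A.5}$$
The matrix $\Xi_R$ starts at zero, so summing the first bound in (A.3) gives the claimed bound on $\kappa$.

*The linear part.* Put $m_A=p_A\delta_A$ for the classes $R,B_1,\dots,B_b$, and $m_A=-p_A\delta_A$ for $A_1,\dots,A_b$. Let $\alpha_A=1/(kNp_A)$. Apart from its error term and the martingale increment, (A.4) says that a step of a join of $A$ and $B$ acts by
$$m_A\mapsto(1-\alpha_A)m_A+\alpha_Bm_B,\qquad m_B\mapsto(1-\alpha_B)m_B+\alpha_Am_A .$$
This is the forward equation of a Markov chain on the classes. Since $1-\alpha_A=p_A^+/p_A$, the probability that the chain stays in $A$ throughout a time interval is the ratio of the final to the initial value of $p_A$.

Let $G_A(t)$ be the probability that the chain ends in $R$, given that it is in $A$ after step $t$. At levels $i\ge2$, the value of $p_R$ at the end equals the value of $p_A$ for each subgadget output at the start. Solving the recursion gives (7.1), with coefficients $g=\pm G_A(0)$ indexed by the subgadget outputs $A$. At level $1$ all the $\delta_j$ vanish, so we may use the same coefficients.

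A chain started in $A_j$ is in $A_j$ after the join with $B_j$ with probability at least $1/2$, since the jump probabilities in that join are equal and at most $1/2$. It then jumps to $R$ with probability $1/2$, because $p_{A_j}$ falls from $2d/k$ to $d/k$. It stays in $R$ to the end with probability at least $1/2$. Thus $G_{A_j}(0)\ge1/8$, which proves Item 1.

Define $\nu$ to be the contribution of the stopped martingale increments to the solution, and define $\varrho$ by (7.1). All propagation coefficients are bounded. So in a good gadget, (A.5) gives the bound on $\varrho$. The absolute increments and drifts of each $\delta_A^c$ have bounded sums, so $\nu$ is always bounded. This proves Item 3 on $\mathcal N$ as well. Freedman's inequality with $v,R=O(1/N)$ gives $\|\nu^c\|_{L^q}\le CqN^{-1/2}$.

It remains to bound the variance at level $1$ from below. During the last join, $G_R(t)\ge1-1/b\ge3/4$ and $G_{A_b}(t)\le1/2$. Given the edge, (3.2) shows that the part of the increment of $\nu$ that depends on the chosen color $c$ is
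$$-\frac{G_R(t)-G_{A_b}(t)+O(\vartheta)}{N(1-bd/k)}\,\mathbf e_c .$$
At least two colors are available, so the conditional variances of the coordinates sum to $\Omega(N^{-2})$. There are $dN$ such steps. At level $1$ we have $\bar\kappa=0$, so all of them are reached with probability $1-o(1)$. By color symmetry, $\mathbb E(\nu^c)^2=\Omega(d/(kN))=\Omega(1/N)$. This completes Item 2. ∎
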